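\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\uK}{\underline{K}}
\newcommand{\CA}{$C^*$-algebra}

\title{Classification of non-nuclear simple \CA s\\ with few completely positive maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
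\maketitle

\begin{abstract}
We study unital separable simple \CA s whose completely positive maps are, approximately, inner plus nuclear. We classify those which are purely infinite, and those which are exact, have tracial rank zero and satisfy the UCT. The invariant is the usual $K$-theoretic one, together with the class of the algebra under mutual approximate completely positive factorization. Every unital separable \CA\ has the same invariant as exactly one of the purely infinite algebras.
\end{abstract}

\section{Introduction}

Two of the basic theorems of the Elliott program are the classification of purely infinite simple nuclear \CA s by Kirchberg and Phillips (\cite{K}, \cite{Ph}), and Lin's classification of simple nuclear \CA s of tracial rank zero which satisfy the UCT (\cite{L3}). They are now part of the classification of all unital separable simple nuclear $\cZ$-stable \CA s in the UCT class (\cite{GLN}, \cite{EGLN}, \cite{TWW}, \cite{CETWW}). The accompanying regularity conjecture of Toms and Winter was recently settled (\cite{OA1}, \cite{EHS}, \cite{Thi}).

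Neither pure infiniteness nor tracial approximation implies nuclearity. Dadarlat \cite{D1} found non-nuclear algebras of tracial rank zero with the $K$-theory of AF-algebras, and Niu and Wang \cite{NW} found an exact algebra of tracial rank zero which is not $\cZ$-stable. Fu and Lin \cite{FL1} showed that much of the regularity theory nevertheless survives in tracial form. In \cite{FL2} they realized the Elliott invariants of classifiable algebras by non-exact ones. It is natural to ask whether classification survives as well, and with what invariant.

Two kinds of results bear on this question. Nuclear homomorphisms from exact \CA s have been classified (\cite{K}, \cite{D2}, \cite{G2}), but an isomorphism of non-nuclear algebras is never nuclear. More recently, isomorphism theorems have been proved for certain reduced free products (\cite{HP}, \cite{RFP}; see also \cite{Na}).

Here we extend the theorems of Kirchberg--Phillips and of Lin to a class of non-nuclear algebras defined by an intrinsic condition. A \CA\ is nuclear when all of its completely positive maps are nuclear. In general one must at least allow the inner maps $a\mapsto x^*ax$. We say that $A$ has \emph{property (IN)} if nothing else is needed, that is, if every completely positive map $A\to M_k(A)$ is a point-norm limit of sums of one inner map and one nuclear map. We say that $A$ and $B$ have the same \emph{c.p.~type} if the identity map of each approximately factors, by completely positive contractions, through matrix algebras over the other. Nuclear \CA s have property (IN), and the nonzero ones form a single c.p.~type.

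Our main result (see Theorem \ref{Tmain} below) concerns unital separable simple \CA s $A$ and $B$ with property (IN). If they are purely infinite, then $A\cong B$ if and only if they are unitally $KK$-equivalent and have the same c.p.~type. Neither exactness nor the UCT is assumed. If they are exact, have tracial rank zero and satisfy the UCT, then $A\cong B$ if and only if they have the same Elliott invariant and the same c.p.~type. In both cases the infinite dimensional algebras are $\cZ$-stable.

The class is large. Every unital separable \CA\ $E$ embeds, by a $KK$-equivalence, in a purely infinite simple algebra with property (IN) and the c.p.~type of $E$ (see Theorem \ref{Trange1}). So every possible value of the invariant is taken exactly once. In tracial rank zero, every exact c.p.~type occurs with every non-cyclic countable simple dimension group and every countable $K_1$-group (see Theorem \ref{Trange2}). Property (IN) cannot be dropped in either case (see Example \ref{Eflip}). In the stably finite case we treat only exact algebras of tracial rank zero, and not the whole class studied in \cite{FL1}.

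The main new step is Proposition \ref{Pexist}. It turns a completely positive factorization into approximately multiplicative maps, by adapting the scaling elements of Blackadar and Cuntz \cite{BC} to an approximate commutant. In the purely infinite case it replaces the $\cO_2$-embedding theorem, and the argument then follows Kirchberg's scheme, which he developed for general cones of completely positive maps (\cite{K}; see also \cite{G2}). In tracial rank zero we confine the non-nuclear part of a map to a corner of small trace and cancel it there, which reduces the problem to known theorems on nuclear maps. The examples use Pimsner algebras as in \cite{Ku} and the inductive limits of \cite{D1}. Property (IN) is an analogue of the scalar-plus-compact property of Banach spaces \cite{AH}, and c.p.~type is related to Pisier's local equivalence \cite{Ps}.

Section 2 introduces the two notions. Section 3 sets up a semigroup of approximate morphisms, and Section 4 proves the dilation results on which both cases rest. Sections 5 and 6 give existence and uniqueness theorems for homomorphisms. Section 7 constructs the examples. The classification is assembled in Section 8.

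\section{Preliminaries}

\begin{nota}
We write c.p., c.p.c.\ and u.c.p.\ for completely positive, completely positive contractive, and unital completely positive. Limits of maps are point-norm limits. A c.p.\ map is nuclear if it is a limit of compositions of c.p.\ maps through matrix algebras. A map $\phi$ is $(\cF,\ep)$-multiplicative if $\|\phi(ab)-\phi(a)\phi(b)\|<\ep$ for $a,b\in\cF$. Tensor products are spatial, and $M_\infty(B)=\bigcup_kM_k(B)$. The set of tracial states of $B$ is $T(B)$, and traces are extended to $M_\infty(B)$ without normalization.

A separable \CA\ satisfies the UCT if it is $KK$-equivalent to a commutative one. A $KK$-class is unital if it preserves the $K_0$-class of the unit.
\end{nota}

\begin{df}
Let $A$ and $B$ be separable \CA s. Write $A\preceq B$ if there are c.p.c.\ maps $\alpha_n:A\to M_{k_n}(B)$ and $\beta_n:M_{k_n}(B)\to A$ with $\beta_n\circ\alpha_n\to\id_A$. We say that $A$ and $B$ have the same \emph{c.p.~type} if $A\preceq B$ and $B\preceq A$.
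\end{df}

\begin{prop}\label{Ptype}
Let all the \CA s below be separable, with $B\neq0$.

(1) The relation $\preceq$ is transitive. If $A_1,A_2\preceq B$, then $A_1\oplus A_2\preceq B$.

(2) If $N\ne0$ is nuclear, then $N\preceq B$, and $B\otimes N$ has the c.p.~type of $B$.

(3) If $A\preceq B$ and $B$ is nuclear, or exact, then so is $A$.

(4) If $0\to I\to D\to Q\to0$ has a c.p.c.\ section, then $Q\preceq D\preceq I\oplus Q$.

(5) If $A_n\subset A$, $A_n\preceq B$, and there are c.p.c.\ maps $A\to A_n$ converging to $\id_A$, then $A\preceq B$.

(6) If $A\preceq B$ and both are unital, the maps $\alpha_n$ may be chosen unital.
\end{prop}

\begin{proof}
Parts (1), (2), (5) and the nuclear case of (3) are immediate. If $B$ is exact, every c.p.c.\ map $M_k(B)\to B(H)$ is nuclear. So an inclusion $A\subset B(H)$ is nuclear, and $A$ is exact.

In (4), let $\pi$ be the quotient map and $s$ the section. Then $\pi\circ s=\id_Q$ gives $Q\preceq D$. For positive contractions $e,e'\in I$ consider the c.p.c.\ maps
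\[
x\mapsto(e'xe',\pi(x)),\qquad (y,z)\mapsto e^{1/2}ye^{1/2}+(1-e)^{1/2}s(z)(1-e)^{1/2}.
\]
Their composition is close to $\id_D$ on a given finite set if first $e$, and then $e'$, is taken far out in a quasicentral approximate identity.

For (6), fix a state $\omega$ and replace $\alpha_n$ by $\alpha_n+\omega(\cdot)(1-\alpha_n(1))$. This does no harm, since $0\le\beta_n(1-\alpha_n(1))\le1-\beta_n\alpha_n(1)\to0$.
\end{proof}

\begin{df}
A unital \CA\ $A$ has \emph{property (IN)} if, for every $k$, every c.p.\ map $A\to M_k(A)$ is a limit of maps
\[
a\mapsto x^*ax+\nu(a),
\]
where $x\in M_{1,k}(A)$ and $\nu:A\to M_k(A)$ is a nuclear c.p.\ map.
\end{df}

We use Choi's formula in the following form. Let $D$ be unital and let $\Phi:M_k\otimes B\to D$ be c.p. Then $\Phi'(b)=\sum_{i,j}e_{ij}\otimes\Phi(e_{ij}\otimes b)$ is a c.p.\ map $B\to M_k(D)$, and
\begin{equation}\label{choi}
\Phi(y)=c^*(\id_k\otimes\Phi')(y)c,\qquad\text{where } c=\textstyle\sum_ie_i\otimes e_i\otimes1_D.
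\end{equation}
Taking $B=\C$, every c.p.\ map $\eta:M_r\to D$ has the form
\begin{equation}\label{choi2}
\eta(t)=y^*(t\otimes1_r\otimes1_D)y\quad\text{with } y\in M_{r^2,1}(D).
\end{equation}

\begin{lem}\label{LIN}
(1) If $B$ has property (IN), then every c.p.\ map $M_k(B)\to M_l(B)$ is a limit of maps $y\mapsto x^*yx+\nu(y)$ with $x\in M_{k,l}(B)$ and $\nu$ nuclear. In particular, $M_k(B)$ has property (IN). If one can always take $\nu=0$ for $B$, then one can do so here.

(2) Let $D$ be unital and let $0\to I\to D\to Q\to0$ have a c.p.c.\ section. If $I$ is nuclear and $Q$ has property (IN), then so does $D$.

(3) Let $A=\overline{\bigcup_nA_n}$ be an increasing union of unital subalgebras, with conditional expectations $\Psi_n:A\to A_n$. If each $A_n$ has property (IN), then so does $A$.
\end{lem}

\begin{proof}
For (1), approximate $\Phi'$ in \eqref{choi}.

For (2), let $\phi:D\to M_k(D)$ be c.p., and fix a finite set $\cF\subset D$. Let $\pi$, $s$ and $e$ be as in the previous proof. On $\cF$, the map $\phi$ is close to the sum of the nuclear map $\phi(e^{1/2}\cdot e^{1/2})$ and $\phi_1\circ\pi$, where
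\[
\phi_1(z)=\phi\big((1-e)^{1/2}s(z)(1-e)^{1/2}\big).
\]
Apply property (IN) to $\pi\circ\phi_1$, and lift. We obtain $x\in M_{1,k}(D)$ and a nuclear map $\nu$ such that $\phi_1\pi(a)-x^*ax-\nu(a)$ is close to $M_k(I)$ for $a\in\cF$. For $f$ far out in a quasicentral approximate identity of $M_k(I)$, the element $\phi_1\pi(a)$ is then close to
\[
f^{1/2}\phi_1\pi(a)f^{1/2}+(1-f)^{1/2}\big(x^*ax+\nu(a)\big)(1-f)^{1/2}.
\]
The first term is a map into $M_k(I)$, so it is nuclear.

For (3), approximate a given c.p.\ map $\phi$ by $\Psi_n\circ\phi\circ\Psi_n$. Apply property (IN) to $\Psi_n\circ\phi|_{A_n}$, and extend the nuclear part $\nu$ to $A$ as $\nu\circ\Psi_n$.
\end{proof}

\begin{prop}\label{Poinfty}
Let $B$ be a unital separable purely infinite simple \CA\ with property (IN). Then $B\cong B\otimes\cO_\infty$, and every c.p.\ map $M_k(B)\to M_l(B)$ is a limit of maps $y\mapsto x^*yx$.
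\end{prop}

\begin{proof}
By \cite[Proposition 1.7]{KP}, every nuclear u.c.p.\ map $B\to B$ is a limit of compressions by isometries. A nuclear c.p.\ map $B\to M_k(B)$ is a limit of maps $b\,\nu'(\cdot)\,b$ with $b\ge0$ and $\nu'$ nuclear and unital, and $M_k(B)$ is a corner of $B$. Hence every such map is a limit of inner maps. By property (IN), every c.p.\ map $B\to M_k(B)$ is therefore a limit of maps $a\mapsto x^*ax+y^*ay$.

Apply this to $a\mapsto a\otimes1_4$, and let $B_\omega$ be an ultrapower. We get $z\in M_{2,4}(B_\omega)$ with $z^*(a\otimes1_2)z=a\otimes1_4$ for $a\in B$. Expanding $|(a\otimes1_2)z-z(a\otimes1_4)|^2$ shows that $z$ is an isometry with entries in $F=B_\omega\cap B'$. So $F$ has no characters. By \cite{OA2}, a unital separable \CA\ whose central sequence algebra has no characters is $\cZ$-stable.

Let $D\subset F$ be the unital \CA\ generated by the entries of $z$. Then $\cZ$ embeds unitally in $F\cap D'$, so $D\otimes\cZ$ maps unitally to $F$. In $D\otimes\cZ$ we have $4[1]\le2[1]$, hence $3\cdot2[1]\le2\cdot[1]$. Almost unperforation (\cite[Theorem 4.5]{R2}) gives $2[1]\le[1]$. Thus $\cO_\infty$ embeds unitally in $F$, and $B\cong B\otimes\cO_\infty$ (\cite[Theorem 2.2]{TW1}).

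Finally, let $s_1,s_2$ be approximately central isometries with orthogonal ranges. Then $x^*ax+y^*ay$ is close to $(s_1x+s_2y)^*a(s_1x+s_2y)$. Lemma \ref{LIN}(1) completes the proof.
\end{proof}

The preprint \cite{OA2} is used in no other proof, and it is not needed if $\cZ$-stability is assumed.

\section{Approximate morphisms}

In this section $A$, $B$ and $D$ are unital separable \CA s.

\begin{df}
An \emph{approximate morphism} $\phi:A\to B$ is a sequence of c.p.c.\ maps $\phi_n:A\to M_{k_n}(B)$ such that each $\phi_n(1)$ is a projection and $\|\phi_n(ab)-\phi_n(a)\phi_n(b)\|\to0$ for $a,b\in A$. A homomorphism is regarded as a constant sequence. We call $\phi$ \emph{unital} if $\phi_n(1)=1_B$ for all $n$, and \emph{nuclear} if each $\phi_n$ is nuclear. We call $\phi$ \emph{split} if there are c.p.c.\ maps $\beta_n:M_{k_n}(B)\to A$ with $\beta_n\circ\phi_n\to\id_A$.

Write $\phi\cong\psi$ if there are $v_n\in M_\infty(B)$ with $v_n^*v_n=\phi_n(1)$ and $v_nv_n^*=\psi_n(1)$ for large $n$, such that
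\[
\|v_n\phi_n(a)v_n^*-\psi_n(a)\|\to0\quad\text{for all }a\in A.
\]
The equivalence classes form an abelian semigroup under direct sum, which we write as $+$. Write $\phi\le\psi$ if $\psi\cong\phi+\chi$ for some $\chi$.
\end{df}

If $\phi$ is split and $\phi\le\psi$, then $\psi$ is split. Two unital homomorphisms are equivalent exactly when they are approximately unitarily equivalent. Any asymptotically multiplicative sequence of c.p.c.\ maps becomes an approximate morphism after an asymptotically small correction, namely conjugation by a function of $\phi_n(1)$ (see \cite[Lemma 2.12]{FL1}). We make such corrections without comment.

\begin{lem}\label{Lsummand}
Let $\phi,\psi:A\to B$ be approximate morphisms. Let $(x_n)$ be a bounded sequence in $M_\infty(B)$ with $\|x_n^*\psi_n(a)x_n-\phi_n(a)\|\to0$ for all $a\in A$. Then $\phi\le\psi$. If each $x_n$ is a unitary in a matrix algebra containing the ranges of $\phi_n$ and $\psi_n$, then $\phi\cong\psi$.
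\end{lem}

\begin{proof}
For large $n$, the element $\psi_n(1)x_n\phi_n(1)$ is close to a partial isometry $v_n$ with $v_n^*v_n=\phi_n(1)$ and $v_nv_n^*\le\psi_n(1)$. We have $v_n^*\psi_n(a)v_n-\phi_n(a)\to0$. Expanding $|\psi_n(a)v_n-v_n\phi_n(a)|^2$ shows that it tends to $0$. So $q_n=\psi_n(1)-v_nv_n^*$ asymptotically commutes with $\psi_n(a)$, and $\psi\cong\phi+(q_n\psi_n(\cdot)q_n)$. If the $x_n$ are unitaries, then $q_n=0$ for large $n$.
\end{proof}

The next lemma is a standard intertwining argument (cf.\ \cite{G1}).

\begin{lem}\label{Lcauchy}
If all subsequences of an approximate morphism $\phi:A\to B$ are equivalent, then $\phi$ is equivalent to a homomorphism $A\to M_k(B)$ for some $k$.
\end{lem}

\begin{proof}
Let $\cF\subset A$ be finite and let $\ep>0$. For all large $m$ and $n$, some partial isometry from $\phi_n(1)$ onto $\phi_m(1)$ conjugates $\phi_n$ to within $\ep$ of $\phi_m$ on $\cF$. Otherwise there would be two inequivalent subsequences. Apply this with $\ep=2^{-j}$ and increasing finite sets with dense union, and conjugate successively. A subsequence of $\phi$ is then equivalent to a convergent sequence of maps into a fixed corner. Its limit is a homomorphism.
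\end{proof}

\begin{rem}\label{Rcomp}
Let $\phi:A\to B$ and $\psi:B\to D$ be approximate morphisms, and extend $\psi_n$ entrywise to matrices. By separability, $(\psi_{m(n)}\circ\phi_n)$ is an approximate morphism if $m(n)\to\infty$ fast enough. So is $(\psi_n\circ\phi_{m(n)})$ if $m(n)\to\infty$ slowly enough. We call these the \emph{fast} and \emph{slow} compositions, and write $\psi\phi$ for either.

They depend on $m(n)$. However, an equivalence is witnessed by one sequence of partial isometries, so a single choice of $m(n)$ preserves any finite list of equivalences among the factors. Likewise, $m(n)$ can be chosen so that a composition of split factors is split. Composition distributes over sums. No reindexing is needed when one factor is a homomorphism.
\end{rem}

\section{Dilation of completely positive maps}

Throughout this section $A$ and $B$ are unital and separable, $B$ has property (IN), $A\preceq B$, and one of the following holds:

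(I) $B$ is purely infinite and simple;

(F) $A$ is quasidiagonal.

\begin{lem}\label{Ldom}
Let $\cG$ be a finite subset of the unit ball of $A$ containing $1$, and let $\ep>0$. Let $\alpha:A\to M_k(B)$ and $\beta:M_k(B)\to A$ be c.p.c.\ maps such that $\alpha(1)$ is a projection and $\|\beta\alpha(a)-a\|<\ep$ for $a\in\cG$. Then, for every c.p.c.\ map $\psi:A\to M_l(B)$, there are a $(\cG,\ep)$-multiplicative u.c.p.\ map $\rho:A\to M_d\subset M_d(B)$ and a contraction $z\in M_{k+d,l}(B)$ such that
\[
\|z^*(\alpha(a)\oplus\rho(a))z-\psi(a)\|<2\ep\quad\text{for all }a\in\cG.
\]
In case (I) the summand $\rho$ may be omitted.
\end{lem}

\begin{proof}
Apply Lemma \ref{LIN}(1) to $\psi\circ\beta$. We obtain $x\in M_{k,l}(B)$ and a nuclear map $\nu:A\to M_l(B)$ with $\|x^*\alpha(a)x+\nu(a)-\psi(a)\|<\ep$ for $a\in\cG$. In case (I) we may take $\nu=0$, by Proposition \ref{Poinfty}.

In case (F), formula \eqref{choi2} shows that $\nu$ is a limit of maps $y^*\omega(\cdot)y$, where $\omega$ is a u.c.p.\ map into scalar matrices and $y$ is a matrix over $B$. Each $\omega$ is a compression of a faithful unital representation of infinite multiplicity on a separable Hilbert space. Such a representation is quasidiagonal (\cite[Section 7.2]{BO}). Cutting it by a large, almost invariant projection of finite rank, we may replace $\omega$ by a $(\cG,\ep)$-multiplicative map $\rho$.

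Let $z$ be the column with entries $\alpha(1)x$ and $y$. The required estimate holds with $\ep$ in place of $2\ep$. Taking $a=1$ gives $\|z\|^2<1+\ep$. Now divide $z$ by $(1+\ep)^{1/2}$.
\end{proof}

\begin{cor}\label{Cdom}
Let $\phi,\psi:A\to B$ be approximate morphisms, with $\phi$ split. In case (I), $\psi\le\phi$. In case (F), $\psi\le\phi+\rho$ for some nuclear approximate morphism $\rho$.
\end{cor}

\begin{proof}
Apply Lemma \ref{Ldom} to $\phi_n$ and $\psi_n$, with $\cG$ increasing and $\ep$ decreasing slowly. Then use Lemma \ref{Lsummand}.
\end{proof}

In the next two proofs, $\cF$ is a finite self-adjoint subset of the unit ball of $A$ containing $1$, and $\cG=\cF\cdot\cF$. We write $x\approx y$ if $\|x-y\|\le C\ep^{1/2}$ for an absolute constant $C$, where $\ep>0$ is small.

\begin{prop}\label{Pexist}
There is a split approximate morphism from $A$ to $B$.
\end{prop}

\begin{proof}
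Choose a u.c.p.\ map $\alpha:A\to M_k(B)$ and a c.p.c.\ map $\beta$ with $\|\beta\alpha(a)-a\|<\ep$ on $\cG$. It suffices to find a c.p.c.\ map $\phi$ into a matrix algebra over $B$ such that $\phi(1)$ is a projection, $\phi(ab)\approx\phi(a)\phi(b)$ on $\cF$, and $\alpha$ is a corner of $\phi$.

By Kasparov's dilation and stabilization theorems \cite{Ka}, $\alpha$ is a corner of a unital representation of $A$ on the Hilbert module $\ell^2(B)$. Take two copies of it. We get a unital representation $\pi$ on $\ell^2(B)$ whose compressions to the first $k$ coordinates, and to the next $k$ coordinates, both equal $\alpha$. Let $e$ and $f$ be the projections onto these two blocks.

Convex combinations of the projections $1_j$, $j\ge2k$, contain a quasicentral approximate identity. So there is a positive contraction $h\in M_m(B)$, for some $m$, such that $h(e+f)=e+f$, and such that $h^{1/2}$ and $(1-h)^{1/2}$ commute with $\pi(\cF)$ within $\ep$.

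Apply Lemma \ref{Ldom} to $\psi=h^{1/2}\pi(\cdot)h^{1/2}$ to obtain $\rho$ and $z$. Put $\pi'=\pi\oplus\rho$. Regard $z$ as an operator $\ell^2(B)\to\ell^2(B)\oplus B^d$ which vanishes beyond the first $m$ coordinates and has range in $e\ell^2(B)\oplus B^d$. Then
\begin{equation}\label{zpi}
\|z^*\pi'(a)z-h^{1/2}\pi(a)h^{1/2}\|<2\ep\quad\text{for all }a\in\cG.
\end{equation}
For $a\in\cF$, expand $|\pi'(a)z-z\pi(a)|^2$ and $|\pi(a)h^{1/2}-h^{1/2}\pi(a)|^2$. By \eqref{zpi} and the approximate multiplicativity of $\rho$, they differ by at most $9\ep$. Hence $\pi'(a)z\approx z\pi(a)$.

Put
\[
w=z+(1-h)^{1/2}:\ \ell^2(B)\to\ell^2(B)\oplus B^d,
\]
where the second term maps into the first summand. The two terms have orthogonal ranges, because $(1-h)e=0$. So $w^*w=z^*z+1-h\approx1$. Thus $v=w(w^*w)^{-1/2}$ is an isometry, and $\pi'(a)v\approx v\pi(a)$ for $a\in\cF$.

The projection $P=1-vv^*$ therefore satisfies $P\pi'(a)\approx\pi'(a)P$ for $a\in\cF$. The operator $w$ maps $B^m$ into $B^m\oplus B^d$ and is the identity beyond the first $m$ coordinates. So $P\in M_{m+d}(B)$. Moreover $fw=0$, so $f\le P$. The map $\phi=P\pi'(\cdot)P$ has the required properties.
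\end{proof}

\begin{prop}\label{Pstable}
Let $\phi,\psi:A\to B$ be unital homomorphisms with the same class in $KK(A,B)$. Then $\phi+\gamma\cong\psi+\gamma$ for some approximate morphism $\gamma$.
\end{prop}

\begin{proof}
We use the stable uniqueness theorem of Dadarlat and Eilers \cite[Section 3]{DE1}, which holds for all separable \CA s. It gives a representation $\sigma$ of $A$ on $\ell^2(B)$, not necessarily unital, and a unitary $u=1+t$ on $B\oplus\ell^2(B)$, with $t$ compact, such that
\[
u\,(\phi\oplus\sigma)(a)\approx(\psi\oplus\sigma)(a)\,u\quad\text{for }a\in\cF.
\]
We may assume that $t$ is supported on $B\oplus B^m$. Choose $l>m$ with $\|(1-1_l)\sigma(a)1_m\|<\ep$ on $\cF$, and put $\sigma_l=1_l\sigma(\cdot)1_l$.

Apply Lemma \ref{Ldom} to $\sigma_l$, taking for $\alpha$ a late term of a split approximate morphism. We obtain a $(\cG,\ep)$-multiplicative map $\gamma=\alpha\oplus\rho\oplus0_l$ and an isometry $z$ with $\|z^*\gamma(a)z-\sigma_l(a)\|<2\ep$ on $\cG$. Here the zero summand is used to complete the contraction given by the lemma to an isometry. For $a\in\cF$, the element $|(\gamma(a)z-z\sigma_l(a))1_m|^2$ is within $7\ep$ of
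\[
1_m\big(\sigma_l(a^*a)-\sigma_l(a)^*\sigma_l(a)\big)1_m=|(1-1_l)\sigma(a)1_m|^2.
\]
So $\gamma(a)z1_m\approx z\sigma_l(a)1_m$.

Put $Z=1_B\oplus z$ and $u'=1+ZtZ^*$. Then $u'$ is a unitary matrix over $B$, and for $a\in\cF$,
\[
u'(\phi\oplus\gamma)(a)-(\psi\oplus\gamma)(a)u'
\approx Z\big(u(\phi\oplus\sigma_l)(a)-(\psi\oplus\sigma_l)(a)u\big)Z^*\approx0.
\]
Let $\cF$ increase and $\ep\to0$, and apply Lemma \ref{Lsummand}.
\end{proof}

\section{Homomorphisms into purely infinite simple \CA s}

In this section $B$ is a unital separable purely infinite simple \CA\ with property (IN), and $A$ is any unital separable \CA\ with $A\preceq B$.

\begin{lem}\label{Lgroup}
The classes of split approximate morphisms $A\to B$ form a group. Its neutral element is represented by a homomorphism.
\end{lem}

\begin{proof}
Let $\phi$ be split (Proposition \ref{Pexist}). By Corollary \ref{Cdom}, $\phi\cong2\phi+\chi$ for some $\chi$. Then $\theta=\phi+\chi$ is split and $\phi+\theta\cong\phi$. If $\psi$ is split, then $\phi\le\psi$, so $\psi+\theta\cong\psi$. Also $\theta\cong2\psi+\chi'$ for some $\chi'$, so $\psi+\chi'$ is a split inverse of $\psi$.

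Every subsequence of $\theta$ is split and idempotent, so it is equivalent to $\theta$. Lemma \ref{Lcauchy} applies.
\end{proof}

\begin{thm}\label{Tinf}
Every unital class $\kappa\in KK(A,B)$ is represented by a split unital homomorphism $A\to B$. Any two such representatives are approximately unitarily equivalent.
\end{thm}

\begin{proof}
Let $\phi$ and $\psi$ be two representatives. Proposition \ref{Pstable} gives $\phi+\gamma\cong\psi+\gamma$. After adding $\phi$ to $\gamma$, we may assume that $\gamma$ is split. So $\phi\cong\psi$, by Lemma \ref{Lgroup}.

For existence, let $A^\dagger=A\oplus\C$ be the unitization of $A$. Since $A^\dagger\otimes\cO_\infty\preceq B$, Lemma \ref{Lgroup} gives a split homomorphism $A^\dagger\otimes\cO_\infty\to M_k(B)$. Let $B'$ be the corner determined by the image of the unit. By restriction we get a split unital homomorphism $\theta:A^\dagger\to B'$, and isometries $s_1,s_2,\dots\in B'$ with orthogonal ranges which commute with $\theta(A^\dagger)$. Identify $KK(A,B)$ with $KK(A,\cK\otimes B')$.

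Let $\theta_\infty=1\otimes\theta:A^\dagger\to M(\cK\otimes B')$. By Lemma \ref{Ldom}, every c.p.c.\ map $A^\dagger\to\cK\otimes B'$ is a limit of maps $W_n^*\theta_\infty(\cdot)W_n$, where $W_n$ is a contraction supported in the $n$-th row. By Thomsen's criterion \cite[Theorem 2.1]{Tho}, $\theta_\infty$ is unitally absorbing. In particular, for every unital representation $\sigma_0$ of $A^\dagger$, the sum $\sigma_0\oplus\theta_\infty$ is unitarily equivalent to $\theta_\infty$ modulo $\cK\otimes B'$.

It follows that every class in $KK(A,B)$ is given by a Cuntz pair of the form $(\rho,\theta_\infty)$. Indeed, take any Cuntz pair $(\rho_0,\rho_1)$ and extend it unitally to $A^\dagger$. Let $\sigma$ be the sum of $\theta_\infty$ and infinitely many copies of $\rho_0\oplus\rho_1$. Both $\rho_i\oplus\sigma$ are unitarily equivalent to $\sigma$, so $[\rho_0,\rho_1]=[w\sigma w^*,\sigma]$ for some unitary $w$. After a conjugation, $\sigma$ agrees with $\theta_\infty$ modulo $\cK\otimes B'$. Then
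\[
[w\sigma w^*,\sigma]=[\sigma,\theta_\infty]+[w\theta_\infty w^*,\theta_\infty]+[\theta_\infty,\sigma]=[w\theta_\infty w^*,\theta_\infty].
\]

Choose $\rho$ with $[\rho,\theta_\infty]=\kappa-2[\theta|_A]$. Define $j:\cK\otimes B'\to B'$ by $j(e_{il}\otimes b)=s_ibs_l^*$. Then $\theta(a)j(x)=j(\theta_\infty(a)x)$. So $(x,a)\mapsto j(x)+\theta(a)$ is a homomorphism on the split extension of $A$ by $\cK\otimes B'$ which $\theta_\infty$ determines. Composing it with the second splitting, given by $\rho$, we obtain a homomorphism
\[
\phi_0(a)=\theta(a)+j\big(\rho(a)-\theta_\infty(a)\big),\qquad a\in A.
\]
The difference of the classes of the two splittings is the image of $[\rho,\theta_\infty]$, and $j$ induces the canonical isomorphism in $KK$. Hence $[\phi_0]-[\theta|_A]=[\rho,\theta_\infty]$.

Thus $\phi=\phi_0\oplus\theta|_A$ is split and has class $\kappa$. The projection $\phi(1)$ is nonzero and has class $[1_B]$, so it is equivalent to $1_B$ (\cite{Cu}). A conjugate of $\phi$ is therefore unital.
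\end{proof}

\section{Homomorphisms into \CA s of tracial rank zero}

\begin{nota}
Let $\mathcal T_0$ be the class of unital separable simple infinite dimensional \CA s of tracial rank zero. Such algebras are quasidiagonal and have real rank zero and stable rank one. Their projections satisfy $p\lesssim q$ whenever $\tau(p)<\tau(q)$ for all tracial states $\tau$. The class is closed under matrix algebras and nonzero corners (see \cite{L1}).

Let $\uK$ denote total $K$-theory. For an approximate morphism $\phi:A\to B$ and $x\in\uK(A)$, the class $(\phi_n)_*(x)$ is defined for large $n$. This gives a homomorphism
\[
\uK(\phi):\uK(A)\to\textstyle\prod_n\uK(B)\big/\bigoplus_n\uK(B).
\]
It is additive in $\phi$ and depends only on the equivalence class. We call $\phi$ \emph{null} if $\max_{\tau\in T(B)}\tau(\phi_n(1))\to0$.
\end{nota}

We need three known results on nuclear maps. None of them requires the target to be nuclear.

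\begin{thm}\label{Tknown}
Let $A,B,C\in\mathcal T_0$. Suppose that $A$ is exact, that $C$ is nuclear, and that both satisfy the UCT.

(1) {\rm(\cite[Theorem 1.1]{D2})} If $\kappa\in KK(A,B)$ is unital and order preserving on $K_0$, there is a nuclear unital homomorphism $A\to B$ which agrees with $\kappa$ on $\uK(A)$.

(2) {\rm(\cite{LN})} If $\kappa\in KK(C,B)$ is unital and maps $K_0(C)_+\setminus\{0\}$ into $K_0(B)_+\setminus\{0\}$, then $\kappa$ is the class of a unital homomorphism.

(3) {\rm(\cite[Theorem 2.3]{L2}; see also \cite{DE2})} For each finite set $\cF\subset C$ and $\ep>0$, there are finite sets $\cG\subset C$ and $\mathcal P\subset\uK(C)$, and $\delta>0$, all independent of $B$, with the following property. Any two $(\cG,\delta)$-multiplicative u.c.p.\ maps $C\to B$ which agree on $\mathcal P$ are unitarily equivalent within $\ep$ on $\cF$.
\end{thm}

By (3), applied in corners of matrix algebras over $B$, and cancellation of projections, two approximate morphisms $C\to B$ with the same $\uK$ are equivalent.

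\begin{nota}\label{Nmu}
Let $A\in\mathcal T_0$ be exact and satisfy the UCT. By \cite{EG} and \cite{L1}, there is an AH-algebra $C\in\mathcal T_0$, with no dimension growth, which has the same scaled ordered $K$-theory. By the UCT and Theorem \ref{Tknown}(1), this isomorphism is induced by a unital homomorphism $\lambda:A\to C$, which is then a $KK$-equivalence. By Theorem \ref{Tknown}(2), there is a unital homomorphism $\iota:C\to A$ with $[\iota]=[\lambda]^{-1}$. Put $\mu=\iota\circ\lambda$. It is a nuclear endomorphism of $A$ with $[\mu]=[\id_A]$ in $KK(A,A)$.
\end{nota}

\begin{lem}\label{Lcut}
Let $B\in\mathcal T_0$. Then $\id_B\cong c+s$, where $c$ is split and null, and each $s_n$ maps into a finite dimensional $C^*$-subalgebra of $B$.
\end{lem}

\begin{proof}
Fix a finite subset of $B$. Tracial rank zero gives a finite dimensional subalgebra $F$, with unit $p$ of trace uniformly close to $1$, and a u.c.p.\ map $s':B\to F$, such that $b$ is close to $(1-p)b(1-p)+s'(b)$ on that subset.

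In each summand of $F$, take a nonzero subprojection, of very small trace, of a minimal projection. Move it around by the matrix units, and add up. This gives a projection $g\le p$ of small trace which commutes with $F$, such that $y\mapsto yg$ is injective on $F$. Put
\[
c(b)=(1-p)b(1-p)+s'(b)g,\qquad s(b)=s'(b)(p-g).
\]
By Arveson's theorem, the inverse map $Fg\to F$ extends to a u.c.p.\ map $R:gBg\to F$. The c.p.c.\ map $y\mapsto(1-p)y(1-p)+R(gyg)$ is an approximate left inverse of $c$. Now let the finite set increase.
\end{proof}

\begin{lem}\label{Lsmall}
Let $A,B\in\mathcal T_0$, with $A$ exact. Let $\rho,\psi:A\to B$ be approximate morphisms such that $\rho$ is null and nuclear, and $\liminf_n\min_{\tau\in T(B)}\tau(\psi_n(1))>0$. Then $\rho\le\psi$.
\end{lem}

\begin{proof}
Fix a finite subset $\cF$ of the unit ball containing $1$, and $\ep>0$. Let $A\subset B(H)$ be an irreducible representation. By exactness, there are u.c.p.\ maps $\omega:A\to M_r$ and $\eta:M_r\to B(H)$ with $\|\eta\omega(a)-a\|<\ep$ on $\cF$.

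Put $f_n=\rho_n(1)$. Factor $\rho_n$ approximately by u.c.p.\ maps through a matrix algebra, extend the first factor to $B(H)$, and compose with $\eta$. This gives u.c.p.\ maps $\eta_n:M_r\to f_nM_\infty(B)f_n$ with $\|\eta_n\omega(a)-\rho_n(a)\|<2\ep$ on $\cF$. Note that $\omega$ does not depend on $n$. By \eqref{choi2},
\[
\eta_n(t)=y_n^*(t\otimes1_r\otimes f_n)y_n\quad\text{with }\|y_n\|\le1.
\]

Since $A$ contains no nonzero compact operator, there is an isometry $V:\C^r\to H$ with $\|V^*aV-\omega(a)\|<\ep$ on $\cF$ (\cite[Section 1.7]{BO}). Fix a unit vector $\xi\in H$. By Kadison's transitivity theorem, there are $u_i\in A$ with $u_i\xi=Ve_i$. The pure state given by $\xi$ can be excised (\cite{AAP}), and by real rank zero it can be excised by projections. So there is a nonzero projection $g\in A$ such that the row $w=(u_1g,\dots,u_rg)$ satisfies
\[
\|w^*aw-\omega(a)\otimes g\|<\ep\quad\text{for all }a\in\cF.
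\]

Choose projections $g_n$ with $\|g_n-\psi_n(g)\|\to0$. Since $g$ is full, the traces of $g_n$ are bounded away from $0$ for large $n$. Since $\rho$ is null, $1_r\otimes f_n\lesssim g_n$ for large $n$, say by a partial isometry $t_n$. Put $x_n=\psi_n(w)(1_r\otimes t_n)y_n$. Then $\|x_n\|^2\le1+\ep$ and
\[
\limsup_n\|x_n^*\psi_n(a)x_n-\rho_n(a)\|\le3\ep\quad\text{for all }a\in\cF.
\]
A diagonal argument and Lemma \ref{Lsummand} finish the proof.
\end{proof}

The next lemma replaces a non-nuclear stabilizing summand by a nuclear one, while keeping it small in trace.

\begin{lem}\label{Lswap}
Let $A,B\in\mathcal T_0$, and suppose that $B$ has property (IN). Let $\phi,\psi,\gamma:A\to B$ be approximate morphisms, with $\phi$ and $\psi$ split, $\gamma$ null, and $\phi+\gamma\cong\psi+\gamma$. Then $\phi+\rho\cong\psi+\rho$ for some null nuclear $\rho$.
\end{lem}

\begin{proof}
By Corollary \ref{Cdom}, $\phi+\gamma\le\phi+\rho_0$ with $\rho_0$ nuclear. Write $\id_B\cong c+s$ as in Lemma \ref{Lcut}, and form fast compositions, so fast that $c\rho_0$ is null. We have $c\phi+c\gamma\le c\phi+c\rho_0$. Adding $s\phi+s\gamma$ gives
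\[
\phi+\gamma\le\phi+\rho_1,\qquad\text{where }\rho_1=c\rho_0+s\gamma.
\]
Here $\rho_1$ is nuclear, and it is null because $s\gamma\le\gamma$. Similarly, $\psi+\gamma\le\psi+\rho_2$ with $\rho_2$ null and nuclear.

Let $\zeta=\phi+\gamma\cong\psi+\gamma$. Write $\phi+\rho_1\cong\zeta+\gamma_1$ and $\psi+\rho_2\cong\zeta+\gamma_2$. Then
\begin{align*}
\phi+\rho_1+\rho_2&\cong\psi+\gamma+\gamma_1+\rho_2\cong\zeta+\gamma+\gamma_1+\gamma_2,\\
\psi+\rho_1+\rho_2&\cong\phi+\gamma+\gamma_2+\rho_1\cong\zeta+\gamma+\gamma_1+\gamma_2.
\end{align*}
Take $\rho=\rho_1+\rho_2$.
\end{proof}

\begin{thm}\label{Tuniq}
Let $A,B\in\mathcal T_0$ have property (IN), and suppose that $A$ is exact and satisfies the UCT. If $\phi,\psi:A\to B$ are split unital approximate morphisms with $\uK(\phi)=\uK(\psi)$, then $\phi\cong\psi$.
\end{thm}

\begin{proof}
Write $\id_A\cong c+s$ as in Lemma \ref{Lcut}, and form slow compositions. Put $\phi'=\phi c$ and $\psi'=\psi c$. These are split. Every limit point of a sequence $\tau_n\circ\phi_n$ or $\tau_n\circ\psi_n$, with $\tau_n\in T(B)$, is a tracial state of $A$. So we may arrange that $\phi'$ and $\psi'$ are null.

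On a fixed finite dimensional subalgebra of $A$, the maps $\phi_n$ and $\psi_n$ are eventually close to homomorphisms which agree on $K_0$. Such homomorphisms are unitarily equivalent. So we may also arrange that $\phi s\cong\psi s$. With $\sigma=\phi s$, we have
\begin{equation}\label{decomp}
\phi\cong\phi'+\sigma,\qquad\psi\cong\psi'+\sigma.
\end{equation}
In particular $\uK(\phi')=\uK(\psi')$, and $\tau(\sigma_n(1))\to1$ uniformly on $T(B)$.

Let $\mu=\iota\circ\lambda$ be as in Notation \ref{Nmu}. By Theorem \ref{Tknown}(3), $\phi'\iota\cong\psi'\iota$, and hence $\phi'\mu\cong\psi'\mu$. Proposition \ref{Pstable}, applied to maps from $A$ to itself, gives $\id_A+\gamma_0\cong\mu+\gamma_0$ for some $\gamma_0$. Compose this equivalence with $\phi'$ and with $\psi'$, so slowly that $\gamma=\phi'\gamma_0+\psi'\gamma_0$ is still null. We obtain
\[
\phi'+\gamma\cong\phi'\mu+\gamma\cong\psi'\mu+\gamma\cong\psi'+\gamma.
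\]
By Lemma \ref{Lswap}, $\phi'+\rho\cong\psi'+\rho$ with $\rho$ null and nuclear. By Lemma \ref{Lsmall}, $\rho\le\sigma$. Now \eqref{decomp} gives $\phi\cong\psi$.
\end{proof}

\begin{thm}\label{Texist}
Let $A$ and $B$ be as in Theorem \ref{Tuniq}, with $A\preceq B$. Let $\kappa\in KK(A,B)$ be unital and order preserving on $K_0$. Then there is a split unital homomorphism $A\to B$ which agrees with $\kappa$ on $\uK(A)$.
\end{thm}

\begin{proof}
Let $\nu:A\to B$ be given by Theorem \ref{Tknown}(1). Take a split approximate morphism $A\to B$ (Proposition \ref{Pexist}). Its fast composition with the map $c$ of Lemma \ref{Lcut} is a split null approximate morphism $\chi$. Then $\chi\mu$ is null and nuclear. By Lemma \ref{Lsmall}, $\nu\cong\chi\mu+\nu'$ for some $\nu'$.

Put $\phi=\chi+\nu'$. It is split, and after a conjugation it is unital. Since $\mu$ induces the identity on $\uK(A)$, we have $\uK(\phi)=\uK(\nu)$. Every subsequence of $\phi$ has these three properties. By Theorem \ref{Tuniq} and Lemma \ref{Lcauchy}, $\phi$ is equivalent to a homomorphism, which we may take to be unital.
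\end{proof}

\begin{cor}\label{CZ}
Let $A\in\mathcal T_0$ be exact, satisfy the UCT and have property (IN). Then $A$ is approximately divisible, and hence $\cZ$-stable.
\end{cor}

\begin{proof}
The algebra $C$ of Notation \ref{Nmu} is approximately divisible (\cite{EGL}). So it has approximately central unital finite dimensional subalgebras whose summands all have size at least $6$ (\cite{BKR}). Write each size as $2i+3j$ with $j\le1$. This gives $\id_C\cong2\xi_0+3\eta_0$, where the units of the terms of $\xi_0$ have trace at least $1/4$.

Put $\xi=\iota\xi_0\lambda$ and $\eta=\iota\eta_0\lambda$, so that $\mu\cong2\xi+3\eta$. Let $c$ be as in Lemma \ref{Lcut}, for $A$. By Lemma \ref{Lsmall}, $\xi\cong c\mu+\xi'$ for some $\xi'$. Theorem \ref{Tuniq} now gives $\id_A\cong2(c+\xi')+3\eta$. Thus there is an approximately central sequence of unital homomorphisms $M_2\oplus M_3\to A$. Separable approximately divisible \CA s are $\cZ$-stable by \cite{TW2}.
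\end{proof}

\section{Inductive limits with property (IN)}

Let $D$ be unital and separable, and let $X$ be a countably generated Hilbert $D$-module with a faithful unital left action of $D$. The Toeplitz algebra $T(X)$ is generated by $D$ and the creation operators $T_\xi$ on the Fock module $\bigoplus_{k\ge0}X^{\otimes k}$. They satisfy $T_\xi^*aT_\eta=\langle\xi,a\eta\rangle$. There is a conditional expectation $T(X)\to D$, and the inclusion $D\subset T(X)$ is a $KK$-equivalence (\cite{Pi}).

We also use the following fact from \cite[Section 2.4]{MN}. If $A=\overline{\bigcup_n A_n}$ is separable and there are conditional expectations $A\to A_n$, then $A$ is the homotopy colimit of the $A_n$ in $KK$. So $A$ satisfies the UCT if each $A_n$ does. If each $A_n\subset A_{n+1}$ is a $KK$-equivalence, then so is $A_1\subset A$.

\begin{lem}\label{Ltoep}
If $X$ contains a vector $\xi$ with $\langle\xi,\xi\rangle=1$, then $T(X)\preceq D$.
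\end{lem}

\begin{proof}
Let $T_0$ be the fixed point algebra of the gauge action, with its conditional expectation $\Psi$. Let $s$ be the isometry $T_\xi$. Define $\alpha:T(X)\to M_N(T_0)$ and $\beta:M_N(T_0)\to T(X)$ by
\[
\alpha(x)=\big(\Psi(s^ixs^{*j})\big)_{i,j=1}^N,\qquad\beta(y)=\frac1N\sum_{i,j=1}^Ns^{*i}y_{ij}s^j.
\]
They are c.p., $\alpha(1)$ is a projection, and $\beta(1)=1$. If $x$ has gauge degree $d$ with $|d|\le N$, then $\beta\alpha(x)=(1-|d|/N)x$. So $T(X)\preceq T_0$.

The algebra $T_0$ is the closed union of the \CA s $B_N=J_0+\dots+J_N$, where $J_k$ is the canonical copy of $\cK(X^{\otimes k})$ and $J_0=D$. Restriction to the levels $0,\dots,N$ of the Fock module kills $J_k$ for $k>N$. It is injective on $B_N$, as one sees by examining the levels in turn. So it defines a homomorphic retraction $T_0\to B_N$, and there are split extensions
\[
0\to J_N\to B_N\to B_{N-1}\to0.
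\]
By the stabilization theorem, $J_N$ is a corner of $D\otimes\cK$, so $J_N\preceq D$. Parts (4) and (5) of Proposition \ref{Ptype} give $T_0\preceq D$.
\end{proof}

\begin{thm}\label{Trange1}
Let $E$ be a unital separable \CA. There is a unital separable purely infinite simple \CA\ $P$ with property (IN) and the c.p.~type of $E$, and a unital embedding $E\to P$ which is a $KK$-equivalence.
\end{thm}

\begin{proof}
Put $E_1=E$. Given $E_n$, choose for each $k$ a countable dense set of c.p.\ maps $E_n\to M_k(E_n)$, including the identity when $k=1$. Each of these maps has the form $a\mapsto(\langle\xi_i,a\xi_j\rangle)_{i,j}$ for vectors $\xi_1,\dots,\xi_k$ in its Stinespring module. Let $X_n$ be the direct sum of these modules, and put $E_{n+1}=T(X_n)$. Each chosen map then equals $a\mapsto x^*ax$, where $x=(T_{\xi_1},\dots,T_{\xi_k})\in M_{1,k}(E_{n+1})$.

Let $P=\overline{\bigcup_nE_n}$. There are conditional expectations $\Psi_n:P\to E_n$. So $E\subset P$ is a $KK$-equivalence and $E\preceq P$. Lemma \ref{Ltoep} and Proposition \ref{Ptype}(5) give $P\preceq E$.

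Let $\phi:P\to M_k(P)$ be c.p. Approximating $\Psi_n\circ\phi|_{E_n}$ by the chosen maps shows that $\phi$ is a limit of inner maps. So $P$ has property (IN). Finally, let $a\in P_+$ have norm one, and take a state $\omega$ with $\omega(a)=1$. Applying the above to $\omega(\cdot)1$ gives $x\in P$ such that $x^*ax$ is invertible. Since $P\ne\C$, it is purely infinite and simple.
\end{proof}

\begin{thm}\label{Trange2}
Let $E$ be a unital separable exact \CA. Let $H_0\not\cong\Z$ be a countable simple dimension group with order unit, and let $H_1$ be a countable abelian group. There is an exact $A\in\mathcal T_0$, satisfying the UCT, with property (IN) and the c.p.~type of $E$, such that $K_0(A)\cong H_0$ as scaled ordered groups and $K_1(A)\cong H_1$.
\end{thm}

\begin{proof}
Let $Q$ be a unital Kirchberg algebra satisfying the UCT, with $K_0(Q)=0$ and $K_1(Q)=H_1$. Apply Theorem \ref{Trange1} to $(E\otimes\cO_2)\oplus Q$. The resulting algebra $P$ is $KK$-equivalent to $Q$ and has the c.p.~type of $E$. It is exact, so it embeds unitally in $\cO_2$ (\cite{KP}).

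We first cover $P$ by a residually finite dimensional algebra. The unitized cone over $\cO_2$ is quasidiagonal (\cite{V}), so it embeds unitally in some $\prod_nM_{l_n}/\bigoplus_nM_{l_n}$. Its preimage $N_0$ in the product is nuclear and residually finite dimensional, and it maps onto $\cO_2$. The same holds for
\[
N=\{f\in C([0,1],N_0):f(0)\in\C1\},
\]
which is homotopy equivalent to $\C$. Let $I$ be the kernel of $N\to\cO_2$, and let $G\subset N$ be the preimage of $P$. By the Choi--Effros lifting theorem for $\cO_2$, the extension
\[
0\to I\to G\to P\to0
\]
has a c.p.c.\ section. The inclusion $I\subset N$ is a $KK$-equivalence which factors through $G$. It follows that $G$ satisfies the UCT, that $K_0(G)=\Z[1]$, and that $K_1(G)\cong H_1$. Let $\chi$ be the character of $G$ given by evaluation at $0$. Choose unital representations $\pi_n:G\to M_{d_n}$, each a summand of the next, which separate the points of $G$.

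Let $F=\overline{\bigcup_nF_n}$ be the simple unital AF-algebra with $K_0(F)=H_0$. We may assume that all multiplicities of $F_n\subset F_{n+1}$ exceed $d_n$. Obtain $A_n$ from $F_n$ by replacing its first summand $M_{k_n}$ with $M_{k_n}(G)$. We extend $F_n\subset F_{n+1}$ to an embedding $A_n\subset A_{n+1}$ as follows. Among the copies of $M_{k_n}$ in the first summand of $F_{n+1}$, use one for the identity map of $M_{k_n}(G)$, and use $d_n$ others for $\id\otimes\pi_n$. On all the remaining copies of $M_{k_n}$ in $F_{n+1}$, use $\id\otimes\chi$. Let $A=\overline{\bigcup_nA_n}$, which contains $F$.

Compress to one identical copy of each summand of $A_n$, and apply $\chi$ for the matrix summands. This is a conditional expectation $A_{n+1}\to A_n$, and so there are conditional expectations $A\to A_n$. Each $A_n$ is an extension of $M_{k_n}(P)$ by a nuclear ideal, with a c.p.c.\ section. By Lemma \ref{LIN} and Proposition \ref{Ptype}, $A$ has property (IN) and the c.p.~type of $E$. It is exact and satisfies the UCT. Each inclusion $F_n\subset A_n$ is an order isomorphism on $K_0$, and the connecting maps are isomorphisms on $K_1$. So $A$ has the stated $K$-theory.

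Fix $n$. For $m>n$, let $r_m\in F_m$ be the unit of the identical copy of $M_{k_n}(G)$ in $A_m$. Then $r_m$ commutes with $A_n$, and $(1-r_m)A_n\subset F_m$. Since $r_m$ has rank $k_n$, its trace tends to $0$ uniformly on $T(F)$.

If $b\in(A_n)_+$ is nonzero, then $(1-r_m)b\ne0$ for large $m$, because the $\pi_m$ separate points. So $q\lesssim b$ for some nonzero projection $q\in F$. By approximation, the same holds for every nonzero $b\in A_+$. Hence $A$ is simple. Moreover $r_m\lesssim q$ in $F$ for large $m$. The subalgebras $(1-r_m)F_m(1-r_m)$ therefore show that $A$ has tracial rank zero.
\end{proof}

\section{Classification of simple \CA s with property (IN)}

\begin{thm}\label{Tmain}
Let $A$ and $B$ be unital separable simple infinite dimensional \CA s with property (IN).

(1) Suppose that $A$ and $B$ are purely infinite. Then $A\cong B$ if and only if they have the same c.p.~type and there is a unital $KK$-equivalence from $A$ to $B$.

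(2) Suppose that $A$ and $B$ are exact, have tracial rank zero and satisfy the UCT. Then $A\cong B$ if and only if they have the same c.p.~type and
\[
(K_0(A),K_0(A)_+,[1_A],K_1(A))\cong(K_0(B),K_0(B)_+,[1_B],K_1(B)).
\]

In both cases the algebras are $\cZ$-stable, and the isomorphism can be chosen to induce the given map on $K$-theory.
\end{thm}

\begin{proof}
The conditions are clearly necessary. Conversely, let $\kappa\in KK(A,B)$ be the given equivalence. In case (2), obtain it by lifting the given isomorphism with the UCT. Theorem \ref{Tinf}, or Theorem \ref{Texist}, gives split unital homomorphisms $\phi:A\to B$ and $\psi:B\to A$ for $\kappa$ and $\kappa^{-1}$.

The maps $\psi\circ\phi$ and $\id_A$ are split. They agree in $KK$ in case (1), and on $\uK(A)$ in case (2). By Theorem \ref{Tinf}, or Theorem \ref{Tuniq}, they are approximately unitarily equivalent. The same holds for $\phi\circ\psi$ and $\id_B$. By Elliott's intertwining argument (\cite[Corollary 2.3.4]{R1}), $\phi$ is approximately unitarily equivalent to an isomorphism.

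Proposition \ref{Poinfty} and Corollary \ref{CZ} give $\cZ$-stability.
\end{proof}

\begin{cor}
For every unital separable \CA\ $E$ there is, up to isomorphism, exactly one unital separable purely infinite simple \CA\ with property (IN) which is unitally $KK$-equivalent to $E$ and has the c.p.~type of $E$.
\end{cor}

\begin{proof}
Combine Theorems \ref{Trange1} and \ref{Tmain}.
\end{proof}

\begin{cor}
In both parts of Theorem \ref{Tmain}, the condition on c.p.~types may be replaced by $A\otimes\cO_2\cong B\otimes\cO_2$.
\end{cor}

\begin{proof}
This condition is necessary. It implies equality of c.p.~types, by Proposition \ref{Ptype}(2).
\end{proof}

\begin{rem}
(1) There are infinitely many exact c.p.~types. The completely bounded approximation constant is monotone under $\preceq$. It equals $2n-1$ for the reduced \CA\ of a lattice in $Sp(n,1)$, $n\ge2$ (\cite{CH}, \cite[Section 12.3]{BO}).

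(2) There are uncountably many c.p.~types in all. If $A\preceq B$, the finite dimensional subspaces of $A$ embed almost completely isometrically in $B\otimes\cK$. So one type accounts for only a separable set of three dimensional operator spaces, while the space of all of them is not separable (\cite{JP}).

(3) Every separable existentially closed unital \CA\ $A$, in the sense of \cite{GS}, is covered by Theorem \ref{Tmain}(1). Indeed, a c.p.\ map $A\to M_k(A)$ becomes inner in a Toeplitz algebra containing $A$, so it is approximately inner in $A$. The last paragraph of the proof of Theorem \ref{Trange1} then applies.
\end{rem}

\begin{exm}\label{Eflip}
Let $A$ be unital and not nuclear. Then $A\otimes A$ does not have property (IN), by an argument of Effros and Rosenberg \cite{ER}. Suppose that the flip is approximated by $x^*(\cdot)x+\nu$, where $\nu$ is nuclear and $x=\sum_{i=1}^ru_i\otimes v_i$. Apply this to $a\otimes1$, and slice the first factor by a state $\omega$. Then $a$ is approximated by
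\[
\sum_{i,j}\omega(u_i^*au_j)v_i^*v_j+(\omega\otimes\id)(\nu(a\otimes1)).
\]
The first term factors through $M_r$ by c.p.\ maps. So $\id_A$ would be nuclear.

Now take $A$ from Theorem \ref{Trange2}, with $E$ not nuclear, $H_0=\mathbb Q$ and $H_1=0$. The algebra $A\otimes A$ has tracial rank zero (\cite[Theorem 9.11 and Remark 3.3]{FL1}). It is exact and $\cZ$-stable, satisfies the UCT, and has the Elliott invariant of the universal UHF-algebra. Theorem \ref{Trange2}, applied with $E=A\otimes A$, gives a second algebra with all these properties and the same c.p.~type. The second algebra has property (IN), so the two are not isomorphic. Theorem \ref{Trange1} gives purely infinite examples in the same way. Thus property (IN) cannot be replaced by $\cZ$-stability in Theorem \ref{Tmain}.
\end{exm}

\begin{thebibliography}{99}\small

\bibitem{AAP} C.~Akemann, J.~Anderson and G.~Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. 38 (1986).

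\bibitem{AH} S.~Argyros and R.~Haydon, \emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011).

\bibitem{BC} B.~Blackadar and J.~Cuntz, \emph{The structure of stable algebraically simple $C^*$-algebras}, Amer. J. Math. 104 (1982).

\bibitem{BKR} B.~Blackadar, A.~Kumjian and M.~R{\o}rdam, \emph{Approximately central matrix units and the structure of noncommutative tori}, $K$-Theory 6 (1992).

\bibitem{BO} N.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CETWW} J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White and W.~Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021).

\bibitem{RFP} \emph{Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.

\bibitem{CH} M.~Cowling and U.~Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. 96 (1989).

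\bibitem{Cu} J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981).

\bibitem{D1} M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. 122 (2000).

\bibitem{D2} M.~Dadarlat, \emph{Morphisms of simple tracially AF algebras}, Internat. J. Math. 15 (2004).

\bibitem{DE1} M.~Dadarlat and S.~Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, $K$-Theory 23 (2001).

\bibitem{DE2} M.~Dadarlat and S.~Eilers, \emph{On the classification of nuclear $C^*$-algebras}, Proc. London Math. Soc. 85 (2002).

\bibitem{ER} E.~Effros and J.~Rosenberg, \emph{$C^*$-algebras with approximately inner flip}, Pacific J. Math. 77 (1978).

\bibitem{EG} G.~Elliott and G.~Gong, \emph{On the classification of $C^*$-algebras of real rank zero, II}, Ann. of Math. 144 (1996).

\bibitem{EGL} G.~Elliott, G.~Gong and L.~Li, \emph{Approximate divisibility of simple inductive limit $C^*$-algebras}, Contemp. Math. 228 (1998).

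\bibitem{EGLN} G.~Elliott, G.~Gong, H.~Lin and Z.~Niu, \emph{On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{EHS} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis and S.~White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem{FL1} X.~Fu and H.~Lin, \emph{Tracial approximation in simple $C^*$-algebras}, arXiv:2004.10901.

\bibitem{FL2} X.~Fu and H.~Lin, \emph{Nonamenable simple $C^*$-algebras with tracial approximation}, Forum Math. Sigma 10 (2022).

\bibitem{G1} J.~Gabe, \emph{A new proof of Kirchberg's $\cO_2$-stable classification}, J. Reine Angew. Math. 761 (2020).

\bibitem{G2} J.~Gabe, \emph{Classification of $\cO_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024).

\bibitem{GS} I.~Goldbring and T.~Sinclair, \emph{On Kirchberg's embedding problem}, J. Funct. Anal. 269 (2015).

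\bibitem{GLN} G.~Gong, H.~Lin and Z.~Niu, \emph{A classification of finite simple amenable $\cZ$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).

\bibitem{HP} I.~Hirshberg and N.~C.~Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem{JP} M.~Junge and G.~Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. 5 (1995).

\bibitem{Ka} G.~Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980).

\bibitem{K} E.~Kirchberg, \emph{The classification of purely infinite $C^*$-algebras using Kasparov's theory}, book manuscript.

\bibitem{KP} E.~Kirchberg and N.~C.~Phillips, \emph{Embedding of exact $C^*$-algebras in the Cuntz algebra $\cO_2$}, J. Reine Angew. Math. 525 (2000).

\bibitem{Ku} A.~Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. 217 (2004).

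\bibitem{L1} H.~Lin, \emph{Tracially AF $C^*$-algebras}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{L2} H.~Lin, \emph{Classification of simple tracially AF $C^*$-algebras}, Canad. J. Math. 53 (2001).

\bibitem{L3} H.~Lin, \emph{Classification of simple $C^*$-algebras of tracial topological rank zero}, Duke Math. J. 125 (2004).

\bibitem{LN} H.~Lin and Z.~Niu, \emph{Lifting $KK$-elements, asymptotic unitary equivalence and classification of simple $C^*$-algebras}, Adv. Math. 219 (2008).

\bibitem{MN} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem{Na} N.~Nawata, \emph{Tensor products of the Razak--Jacelon algebra and reduced free group $C^*$-algebras}, arXiv:2612.03081.

\bibitem{NW} Z.~Niu and Q.~Wang, \emph{A tracially AF algebra which is not $\cZ$-absorbing}, M\"unster J. Math. 14 (2021).

\bibitem{OA1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, 2026, github.com/openai/math.

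\bibitem{OA2} OpenAI, \emph{The Kirchberg--R{\o}rdam character criterion}, preprint, 2026, github.com/openai/math.

\bibitem{Ph} N.~C.~Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000).

\bibitem{Pi} M.~Pimsner, \emph{A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$}, Fields Inst. Commun. 12 (1997).

\bibitem{Ps} G.~Pisier, \emph{A non-nuclear $C^*$-algebra with the weak expectation property and the local lifting property}, Invent. Math. 222 (2020).

\bibitem{R1} M.~R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{R2} M.~R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Thi} H.~Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

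\bibitem{Tho} K.~Thomsen, \emph{On absorbing extensions}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem{TWW} A.~Tikuisis, S.~White and W.~Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

\bibitem{TW1} A.~Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{TW2} A.~Toms and W.~Winter, \emph{$\cZ$-stable ASH algebras}, Canad. J. Math. 60 (2008).

\bibitem{V} D.~Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).

\end{thebibliography}

\end{document}
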